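\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{enumparen}{\begin{enumerate}[label=\upshape(\arabic*)]}{\end{enumerate}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\Cx}{\mathcal{C}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
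\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Exactness of generalized Whittaker functors for real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the generalized Whittaker quotient that a nilpotent coadjoint orbit attaches to a smooth representation of a real reductive group.
R.\ Gomez, D.\ Gourevitch and S.\ Sahi conjectured that this construction is an exact functor, as it is for $p$-adic groups.
The conjecture had been verified for admissible representations in special situations, such as regular orbits.
We prove it for all orbits and all smooth Fr\'echet representations of moderate growth, by showing that the higher twisted homology vanishes and the zeroth is Hausdorff.
We also obtain an archimedean form of the Jacquet--Langlands lemma.
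\end{abstract}

\section{Introduction}

For a unipotent $p$-adic group, passing to the coinvariants with respect to a character is an exact functor.
The reason is that the group is a union of compact subgroups \cite[2.33--2.35]{BZ76}.
A real unipotent group has no non-trivial compact subgroup, and two difficulties appear: there may be higher homology, and the subspace by which one divides may fail to be closed.

The coinvariants of most interest for reductive groups are the generalized Whittaker quotients \cite{Ka85,Ya86,MW87}.
They are indexed by nilpotent orbits, and are the local counterparts of Fourier coefficients of automorphic forms.
Gomez--Gourevitch--Sahi \cite[\S1.2]{GGS17} conjectured that the corresponding functors are exact for all real reductive groups.
Gourevitch--Sahi \cite[\S1]{GS19} restated the conjecture, asking for it at least on admissible representations whose Whittaker support lies in the closure of the given orbit.
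Our aim is to prove the conjecture with neither of these two restrictions.

We first fix the objects and recall what was known.
Let $G$ be a real reductive group, by which we mean a finite cover of an open subgroup of the real points of a reductive algebraic group.
Let $\Orb\subset\g^*$ be a nilpotent orbit and $f\in\Orb$.
Using an invariant form, regard $f$ as the nil-negative element of an $\mathfrak{sl}_2$-triple with neutral element $S$, and let $\g=\bigoplus_j\g_j$ be the grading by $\ad(S)$.
The form $\omega(Z,W):=f([Z,W])$ is symplectic on $\g_1$.
Choose a Lagrangian $\mathfrak{l}\subset\g_1$ and set
\[
	\m:=\mathfrak{l}\oplus\g_{\geq2},\qquad M:=\exp(\m),\qquad \chi(\exp X):=e^{\ii f(X)}\quad(X\in\m).
\]
For a smooth Fr\'echet representation $(\pi,V)$ of $G$ of moderate growth, set
\[
	V(\m,f):=\sum_{X\in\m}(\pi(X)-\ii f(X))V,\qquad V_\Orb:=V/\overline{V(\m,f)}.
\]
The continuous dual of $V_\Orb$ is the space $\Wh_\Orb(V):=\Hom_M(V,\chi)$ of generalized Whittaker functionals.
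Up to the normalization of the additive character, these are the spaces of \cite[\S2.5]{GGS17} and \cite[\S2]{GS19}.

\begin{fact}[\cite{Ko78,CHM00}]\label{fact:Regular}
If $G$ is quasi-split and $\Orb$ is regular, then $\Wh_\Orb$ is exact on Casselman--Wallach representations.
\end{fact}

\begin{fact}[{\cite[\S1.2]{GGS17}, based on \cite{AGS15}}]\label{fact:GL}
If $G=\mathrm{GL}(n,\RR)$ or $\mathrm{GL}(n,\CC)$, then $\Wh_\Orb$ is exact on Casselman--Wallach representations with wave front set in $\overline{\Orb}$.
\end{fact}

Other partial results, for characters of certain nilradicals, are due to N.\ Wallach \cite{Wa88} and, for complex groups, to H.\ Matumoto \cite{Ma90}.
For abelian $M$ the question is close to F.\ du Cloux's smooth imprimitivity theorem \cite{dC91}.
The untwisted Casselman--Jacquet functor is studied in the recent paper \cite{CWYZ26}.
None of these results enters the proof of our main theorem.

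\begin{theorem}\label{thm:IntroExact}
Let $\Orb$ be any nilpotent orbit, and let $V$ be any smooth Fr\'echet representation of $G$ of moderate growth.
\begin{enumparen}
	\item $H_q(\m,V\otimes\chi^{-1})=0$ for all $q\geq1$.
	\item $V(\m,f)$ is closed in $V$.
	\item The functors $V\mapsto V_\Orb$ and $V\mapsto\Wh_\Orb(V)$ are exact.
\end{enumparen}
\end{theorem}

In particular, every generalized Whittaker functional on a closed subrepresentation extends to the whole representation.

In the $p$-adic case, the Jacquet--Langlands lemma says that a vector dies in the coinvariants exactly when its twisted integral over a large compact subgroup is zero.
This statement also has a real analogue.
Set $a_s:=\exp(-(\log s)S)$ for $s>0$.
Let $\widetilde V$ be the span of the functionals $\mu\circ\pi(\phi)$, where $\mu$ is a continuous functional on $V$ and $\phi\in C_c^\infty(G)$.
Let $\eta\in C_c^\infty(\m)$ be equal to $1$ near $0$.

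\begin{theorem}\label{thm:IntroJacquet}
For $\lambda\in\widetilde V$ and $v\in V$, the limit
\begin{align}
	I(\lambda,v):=\lim_{s\to\infty}\int_\m\eta(\Ad(a_s)X)\,e^{-\ii f(X)}\lambda(\pi(\exp X)v)\,dX\label{eqn:DefI}
\end{align}
exists and is independent of $\eta$.
A vector $v$ belongs to $V(\m,f)$ if and only if $I(\lambda,v)=0$ for all $\lambda\in\widetilde V$.
\end{theorem}

Our starting point is M.\ Kitagawa's work \cite{Ki26} on discrete decomposability.
There the restriction to a reductive subgroup $H$ is governed by the intersection of a closed invariant cone with $\mathfrak{h}^\perp$.
Kitagawa moves a point of the intersection by a split one-parameter subgroup, rescales it, and passes to the limit.
This produces a weight vector, around which the problem is reduced to a smallest model, in his case $\mathfrak{sl}(2,\RR)$.
For the pair $(M,\chi)$, the place of $\mathfrak{h}^\perp$ is taken by $f+\m^\perp$, and the same limit collapses this space to a single weight vector:
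\begin{align}
	\lim_{t\to\infty}t^{-2}\Ad^*(a_t)\xi=f\qquad(\xi\in f+\m^\perp).\label{eqn:Degeneration}
\end{align}
We use this idea, rather than a theorem of \cite{Ki26}, and apply it to vectors in place of covectors.
The model at $f$ turns out to be a Heisenberg algebra.
There are four steps.
\begin{enumerate}[label=(S\arabic*)]
	\item After a small average over $M$, the vector $\pi(a_t)v$ is localized at $t^2f$. The cost is a power of $t$ that does not depend on the order of localization.
	\item On localized vectors, an explicit formula contracts the homology complex in positive degrees, with an error $O(t^{-1})$.
	\item In degree zero, the error of the same formula is controlled by \eqref{eqn:DefI}.
	\item Iteration makes the errors smaller than the cost in (S1), and the homotopies can then be summed over $t=1,2,4,\ldots$.
\end{enumerate}

Several ingredients have earlier forms.
Conjugation by $a_t$ is the method of F.\ Rodier \cite{Ro75} and M{\oe}glin--Waldspurger \cite{MW87} for $p$-adic groups.
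The contraction \eqref{eqn:Degeneration} also underlies the Kazhdan filtration, used in \cite{Ko78,GG02} to prove algebraic vanishing theorems for modules on which $X-\ii f(X)$ is locally nilpotent for $X\in\m$.
Our localized vectors are modelled on those of Nelson--Venkatesh \cite{NV21}.
Regularized Whittaker integrals of matrix coefficients appear in \cite{LM15,SV17}.

Section \ref{section:Functors} states the theorem in its natural generality, where $G$ need not be reductive.
Section \ref{section:Degeneration} introduces the rescaled operators and proves (S1).
The integral \eqref{eqn:DefI} is constructed in Section \ref{section:Integral}, and (S2) and (S3) occupy Section \ref{section:Homotopy}.
Section \ref{section:Exactness} contains (S4) and an application to Casselman--Wallach representations.

\subsection*{Notation and conventions}

Lie algebras are real and representations are complex.
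For a graded Lie algebra we write $\g_{>1}=\bigoplus_{j>1}\g_j$, and so on.
We set $\jb{X}:=1+|X|$.
The derivative of a function on a vector space in the direction $W$ is denoted by $\nabla_W$.
If $\partial$ is a boundary operator and $H$ has degree one, then $[\partial,H]$ means $\partial H+H\partial$.
The constant implied by $\lesssim$ never depends on the parameter $t$, nor on the vectors and functionals being estimated.

\section{Generalized Whittaker functors}\label{section:Functors}

This section isolates the properties of $(S,f,\m)$ that we need, and deduces the results of the introduction from one general statement.

\subsection{Smooth representations}

From now on, $G$ is any Lie group equipped with a finite-dimensional representation $\tau$ with finite kernel.
Set $\|g\|:=\max(|\tau(g)|,|\tau(g)^{-1}|)$, using the operator norm.
For reductive $G$ we take $\tau$ to be algebraic.

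\begin{definition}
A smooth representation $(\pi,V)$ of $G$ on a Fr\'echet space has \emph{moderate growth} if, for every continuous seminorm $p_0$, there are a continuous seminorm $p_1$ and $b\geq0$ with $p_0(\pi(g)v)\leq\|g\|^bp_1(v)$ for all $g$ and $v$.
We call a continuous seminorm $p$ \emph{moderate} if, for some $b\geq 0$,
\begin{align}
	p(\pi(g)v)\leq\|g\|^bp(v)\qquad(g\in G,\ v\in V).\label{eqn:Moderate}
\end{align}
\end{definition}

If $V$ has moderate growth, each $p_0$ is dominated by a moderate seminorm, namely $p(v):=\sup_g\|g\|^{-b}p_0(\pi(g)v)$.
We define $\widetilde V$ as in the introduction.
It is stable under $\lambda\mapsto\lambda\circ\pi(\nu)$ for every compactly supported measure $\nu$ on $G$.

\subsection{Whittaker data}

\begin{definition}
Let $S\in\g$ be such that $\ad(S)$ is diagonalizable over $\RR$, with eigenspaces $\g_j$.
Let $f\in\g^*$ vanish on $\g_j$ for all $j\neq2$.
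Set $\omega(Z,W):=f([Z,W])$, and let $\g^f$ be the radical of $\omega$.
Let $\m$ be a subspace with
\[
	\g_{>1}\subset\m\subset\g_{\geq1},\qquad\omega(\m,\m)=0.
\]
We call $(S,f,\m)$ a \emph{Whittaker datum}.
It is \emph{non-degenerate} if $\m\cap\g^f=0$.
\end{definition}

The subspace $\m$ is a graded subalgebra.
It acts nilpotently in $\tau$, since it raises the generalized eigenvalues of $S$.
Hence $\exp$ identifies $\m$ with a subgroup $M$, Lebesgue measure on $\m$ is a Haar measure, and $\|\exp X\|$ grows polynomially on $\m$.
We define $\chi$, $a_s$ and $V(\m,f)$ by the formulas in the introduction.
Then $\Ad(a_s)=s^{-j}$ on $\g_j$, and $\|a_s\|$ is bounded by a power of $s$ for $s\geq1$.

Non-degeneracy is an infinitesimal condition.
The flow makes it global.

\begin{lemma}\label{lem:Free}
Let $(S,f,\m)$ be non-degenerate, and set $\kappa(x):=f\circ(e^{-\ad(x)}-1)\in\g^*$ for $x\in\m$.
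Then $\kappa(x)$ vanishes on $\g_{>1}$.
On each compact subset of $\m$, one has $|\kappa(x)|\geq c|x|$ for some $c>0$.
\end{lemma}

\begin{proof}
The first claim holds because $(e^{-\ad(x)}-1)\g_{>1}\subset\g_{>2}$.
The differential of $\kappa$ at $0$ is the injective map $x\mapsto-\omega(x,\cdot)$, so the inequality holds near $0$.
We have $\kappa(\Ad(a_s)x)=s^{-2}\Ad^*(a_s)\kappa(x)$, and $\Ad(a_s)x\to0$ as $s\to\infty$.
Thus $\kappa$ has no zero other than $0$, and compactness gives the rest.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:Main}
Let $(S,f,\m)$ be a non-degenerate Whittaker datum, and let $V$ be a smooth Fr\'echet representation of $G$ of moderate growth.
\begin{enumparen}
	\item The limit \eqref{eqn:DefI} exists and is independent of $\eta$.
	\item $H_q(\m,V\otimes\chi^{-1})=0$ for all $q\geq1$.
	\item $V(\m,f)$ is closed and equals $V^0:=\{v\in V:I(\lambda,v)=0\ (\forall\lambda\in\widetilde V)\}$.
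\end{enumparen}
\end{theorem}

\begin{remark}
Non-degeneracy cannot be omitted.
If $f=0$ and $\m\neq0$, the trivial representation has non-zero $H_1$.
\end{remark}

\begin{proof}[Proof of Theorems \ref{thm:IntroExact} and \ref{thm:IntroJacquet} from Theorem \ref{thm:Main}]
If $S$ is neutral for $f$, then $\g^f\subset\g_{\leq0}$, so the datum is non-degenerate.
Only Theorem \ref{thm:IntroExact} (3) needs a further argument.
Let $0\to V_1\to V_2\to V_3\to0$ be exact.
The long exact sequence of homology and Theorem \ref{thm:Main} give an exact sequence
\[
	0\to(V_1)_\Orb\to(V_2)_\Orb\to(V_3)_\Orb\to0
\]
of Fr\'echet spaces.
By the open mapping theorem, its first map is a closed embedding.
The dual sequence is therefore exact by the Hahn--Banach theorem.
\end{proof}

\section{Degeneration to the weight vector}\label{section:Degeneration}

Here we introduce seminorms that measure localization at $t^2f$, and prove the counterpart of \eqref{eqn:Degeneration} for vectors.

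\subsection{Setting and rescaled operators}

Fix $(S,f,\m)$ and $V$ as in Theorem \ref{thm:Main}.
We may assume that $r:=\dim\m>0$.
Choose a homogeneous basis $Z_1,\ldots,Z_n$ of $\g$ such that $Z_1,\ldots,Z_r$ span $\m$, and declare it orthonormal.
For $t\geq1$ and $Z\in\g$, set
\[
	Y_t(Z):=t^{-1}\pi(Z)-\ii tf(Z),\qquad U_t(Z):=e^{-\ii tf(Z)}\pi(\exp(Z/t)).
\]
Thus $Y_t(Z)$ generates the one-parameter group $U_t(sZ)$.
Set $D_s:=s\Ad(a_s)$, which is $s^{1-j}$ on $\g_j$.
Direct computation gives
\begin{align}
	[Y_t(Z),Y_t(W)]&=\ii\omega(Z,W)+t^{-1}Y_t([Z,W]),\label{eqn:CCR}\\
	Y_t(W)U_t(Z)&=U_t(Z)\bigl(Y_t(W')+\ii tf(W'-W)\bigr),\label{eqn:Conj}\\
	\pi(a_s)Y_t(Z)&=Y_{st}(D_sZ)\pi(a_s),\quad\pi(a_s)U_t(Z)=U_{st}(D_sZ)\pi(a_s),\label{eqn:Flow}
\end{align}
where $W':=e^{-\ad(Z)/t}W$.
As $t\to\infty$, \eqref{eqn:CCR} becomes the Heisenberg relation.

The map $\exp x\mapsto U_t(tx)$ is a representation of $M$.
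Hence, if $\xi_W$ is the left invariant vector field on $M\simeq\m$ given by $W\in\m$, then
\begin{align}
	U_t(tx)Y_t(W)=t^{-1}\xi_W\bigl(U_t(tx)\bigr)\qquad(x\in\m).\label{eqn:LeftInv}
\end{align}

By an \emph{affine expression} we mean an operator $c_0+\sum_ic_iY_t(Z_i)$ whose coefficients are smooth functions of $(t^{-1},Z)\in[0,1]\times\g$ and are polynomial on $[0,1]\times\m$.

\begin{lemma}\label{lem:Identities}
Fix $W\in\g$.
There are affine expressions $L$ and $L'$ such that the following hold.
\begin{enumparen}
	\item $[Y_t(W),U_t(Z)]=U_t(Z)\bigl(\ii\omega(W,Z)+t^{-1}L\bigr)$.
	\item $\nabla_WU_t(Z)=U_t(Z)\bigl(Y_t(W)+\tfrac12\ii\omega(W,Z)+t^{-1}L'\bigr)$.
	\item On a small ball $\mathfrak{u}\subset\g$ about $0$, independent of $t$ and $W$, the function $U_t(Z)Y_t(W)$ is obtained from $U_t(Z)$ by a first order differential operator in $Z$ with coefficients smooth in $(t^{-1},Z)\in[0,1]\times\mathfrak{u}$.
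	\item If $W\in\m$, the same holds on all of $\m$, with a vector field on $\m$ that is polynomial in $(t^{-1},Z)$.
\end{enumparen}
\end{lemma}

\begin{proof}
Expanding $W'$ in \eqref{eqn:Conj} gives (1).
Substituting (1) into Duhamel's formula $\nabla_WU_t(Z)=\int_0^1U_t((1-s)Z)Y_t(W)U_t(sZ)\,ds$ gives (2).

For small $Z$ and $W$, set $Z*W:=t\log(\exp(Z/t)\exp(W/t))$.
By the Campbell--Hausdorff formula, $Z*W=Z+W+t^{-1}\gamma$ with $\gamma$ analytic in $(t^{-1},Z,W)$, and
\[
	U_t(Z)U_t(W)=e^{\ii f(\gamma)}U_t(Z*W).
\]
Differentiation at $W=0$ gives (3).
On $\m$ this formula holds globally, $\gamma$ is polynomial, and $f(\gamma)=0$.
This gives (4).
\end{proof}

We shrink $\mathfrak{u}$ so that $\exp$ is an open embedding on it.

\subsection{Seminorms}

Fix a moderate seminorm $p$, with exponent $b$ in \eqref{eqn:Moderate}.
All constants and exponents below may depend on $p$.
We call the operators $Y_t(Z_i)$ \emph{letters} and their products \emph{words}, allowing the empty word.
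For $v\in V$ and $\lambda\in\widetilde V$, set
\[
	\|v\|_{t,k}:=\max_wp(wv),\qquad\|\lambda\|^*_{t,k}:=\max_w\sup_{p(v)\leq1}|\lambda(wv)|,
\]
where $w$ runs over the words of length at most $k$.
If $\lambda=\mu\circ\pi(\phi)$ with $|\mu|\leq p$, then all $\|\lambda\|^*_{t,k}$ are finite.
So, for a given $\lambda\in\widetilde V$, they are finite once $p$ is large enough.
Estimates involving $\lambda$ are asserted when these numbers are finite.

We say that the letter $Y_t(Z_i)$ is \emph{low} if $Z_i\in\g_{\leq1}$.
Every letter with $Z_i\notin\m$ is low.
If $w_t$ is a word in low letters and $w_{st}$ is the same word with parameter $st$, then \eqref{eqn:Flow} gives
\begin{align}
	w_{st}\,\pi(a_s)=c\,\pi(a_s)\,w_t\quad\text{with }0<c\leq1\qquad(s\geq1).\label{eqn:Low}
\end{align}

\begin{definition}
A family of operators $T_t$ is \emph{bounded} if for each $k$ there is $k'$ with $\|T_tv\|_{t,k}\lesssim\|v\|_{t,k'}$.
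We write $T_t=O(t^{-\delta})$ if $t^\delta T_t$ is bounded.
For a family depending also on $X\in\m$, consider the estimate
\[
	\|T_t(X)v\|_{t,k}\lesssim\jb{X}^N\|v\|_{t,k'}\qquad(X\in\m).
\]
The family is \emph{slowly increasing} if for each $k$ this holds for some $N$ and $k'$.
It is \emph{rapidly decreasing} if for each $k$ and each $N<0$ this holds for some $k'$.
\end{definition}

If $T_t(X)$ is slowly increasing and $T'_t(X)$ is rapidly decreasing, then the product $T_t(X)T'_t(X)$, in this order, is rapidly decreasing.
Since $p$ is arbitrary, our estimates will also show that all vector-valued integrals below converge in $V$.

\begin{lemma}\label{lem:Bounds}
The following hold.
\begin{enumparen}
	\item Uniformly for $Z$ in a compact subset of $\g$, the family $U_t(Z)$ and each of its derivatives in $Z$ are bounded, and $\|\lambda\circ U_t(Z)\|^*_{t,k}\lesssim\|\lambda\|^*_{t,k}$.
	\item The family $U_t(X)$, $X\in\m$, is slowly increasing.
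	\item $\|v\|_{t,k}^2\lesssim p(v)\|v\|_{t,2k}$.
\end{enumparen}
\end{lemma}

\begin{proof}
For (1) and (2), move words across $U_t$ by Lemma \ref{lem:Identities} (1) and apply \eqref{eqn:Moderate}.
Derivatives are handled by Lemma \ref{lem:Identities} (2).

For a letter $Y=Y_t(Z_i)$ and $0<s\leq1$, Taylor's formula reads
\[
	Yv=s^{-1}(U_t(sZ_i)v-v)-s\int_0^1(1-s')U_t(ss'Z_i)Y^2v\,ds'.
\]
Hence $\|v\|_{t,k}\leq C(s^{-1}\|v\|_{t,k-1}+s\|v\|_{t,k+1})$ with $C\geq1$ independent of $s$, $t$ and $k$.
Optimizing in $s$ gives $\|v\|_{t,k}^2\leq4C^2\|v\|_{t,k-1}\|v\|_{t,k+1}$.
Thus the sequence $(2C)^{k^2}\|v\|_{t,k}$ is zero or log-convex, and (3) follows.
\end{proof}

The next lemma is the form that \eqref{eqn:Degeneration} takes for vectors.
What matters is that the factor $\|a_t\|^b$ does not depend on $k$.

\begin{lemma}\label{lem:Average}
Uniformly for $\nu$ in a bounded subset of $C_c^\infty(\m)$, one has
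\[
	\Bigl\|\int_\m\nu(X)U_t(X)\pi(a_t)v\,dX\Bigr\|_{t,k}\lesssim\|a_t\|^b\|v\|_{1,k}.
\]
\end{lemma}

\begin{proof}
Apply a word of length at most $k$ and move it to the right of $U_t(X)$ by Lemma \ref{lem:Identities} (1).
Using \eqref{eqn:CCR}, reorder the resulting words so that the letters from $\m$ come first.
The coefficients produced are polynomial in $(t^{-1},X)$.
Remove the letters from $\m$ one at a time, by Lemma \ref{lem:Identities} (4) and integration by parts.
We are left with a finite sum of integrals $\int\nu'(X)U_t(X)w_t\pi(a_t)v\,dX$, where $\nu'$ stays in a bounded subset of $C_c^\infty(\m)$ and $w_t$ is a word in low letters of length at most $k$.
By \eqref{eqn:Low} and \eqref{eqn:Moderate}, we have $p(w_t\pi(a_t)v)\leq\|a_t\|^b\|v\|_{1,k}$.
\end{proof}

\subsection{The flow on the complex}

Set $\Cx_q:=\bigwedge^q\m\otimes V$ and $\Cx:=\bigoplus_q\Cx_q$.
We extend seminorms to $\Cx$ by taking the maximum over components.
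Let $\varepsilon(X)$ be exterior multiplication by $X\in\m$, and $\iota_i$ contraction with the $i$-th dual basis vector.
Set
\begin{align*}
	\partial_t&:=\sum_{i=1}^r\iota_i\otimes Y_t(Z_i)+t^{-1}\partial_\m\otimes1,\\
	\partial_\m(X_1\wedge\cdots\wedge X_q)&:=\sum_{i<j}(-1)^{i+j-1}[X_i,X_j]\wedge X_1\wedge\cdots\widehat{X_i}\cdots\widehat{X_j}\cdots\wedge X_q.
\end{align*}
Up to sign, $t\partial_t$ is the Chevalley--Eilenberg boundary for the action $X\mapsto tY_t(X)$ of $\m$.
In particular, $\partial:=\partial_1$ computes $H_*(\m,V\otimes\chi^{-1})$, and $\partial\Cx_1=V(\m,f)$.

Define operators on $\Cx$ by
\[
	\UU_t(X):=\textstyle\bigwedge\Ad(\exp(X/t))\otimes U_t(X)\quad(X\in\m),\qquad A_s:=\bigwedge D_s\otimes\pi(a_s).
\]
Then $\exp(X/t)\mapsto\UU_t(X)$ is a representation of $M$ commuting with $\partial_t$.
By Cartan's formula, the generator of $\UU_t(sX)$ is $[\partial_t,\varepsilon(X)]$.
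From \eqref{eqn:Flow} and $[D_sX,D_sX']=sD_s[X,X']$, we get
\begin{align}
	A_s\partial_t=\partial_{st}A_s,\qquad A_s\UU_t(X)=\UU_{st}(D_sX)A_s.\label{eqn:FlowComplex}
\end{align}
So the complexes $(\Cx,\partial_t)$ are all isomorphic.
We transport the seminorms to $(\Cx,\partial)$ by setting $|c|_{t,k}:=\|A_tc\|_{t,k}$.

\begin{proposition}\label{prop:Flow}
There are $e\geq0$, chain maps $\Phi_t$ of $(\Cx,\partial)$, and maps $K$, $K_t$ of degree one such that the following hold for every $k$.
\begin{enumparen}
	\item $p(c)\lesssim t^e|c|_{t,0}$ and $|c|_{t,k}\lesssim|c|_{2t,k}\lesssim|c|_{t,k}$.
	\item $1-\Phi_1=[\partial,K]$ and $\Phi_{2t}-\Phi_t=[\partial,K_t]$.
	\item $p(Kc)\lesssim p(c)$ and $|\Phi_tc|_{t,k}+|K_tc|_{t,k}\lesssim t^e\|c\|_{1,k}$.
\end{enumparen}
\end{proposition}

\begin{proof}
For large $e$, (1) follows from \eqref{eqn:Moderate} and \eqref{eqn:Flow}.
Fix $\nu\in C_c^\infty(\m)$ of integral $1$, and set
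\[
	\Phi_t:=\int_\m\nu(X)\UU_1(D_t^{-1}X)\,dX,\qquad K:=-\int_\m\int_0^1\nu(X)\UU_1(sX)\varepsilon(X)\,ds\,dX.
\]
The claims about $K$ follow from Cartan's formula and \eqref{eqn:Moderate}.
For $1\leq s\leq2$, \eqref{eqn:FlowComplex} gives
\[
	A_t\Phi_{st}=\int_\m\nu(X)\UU_t(D_s^{-1}X)A_t\,dX.
\]
By the formula for the derivative of $\exp$, we have
\[
	\frac{d}{ds}\UU_t(D_s^{-1}X)=\UU_t(D_s^{-1}X)[\partial_t,\varepsilon(W)],
\]
where $W=W(s,t,X)\in\m$ is smooth in $s$ and polynomial in $(t^{-1},X)$.
Hence (2) holds if we define $K_t$ by
\[
	A_tK_t:=\int_1^2\int_\m\nu(X)\UU_t(D_s^{-1}X)\varepsilon(W)A_t\,dX\,ds.
\]
The matrix entries of $\bigwedge D_t$ on $\bigwedge\m$ are at most $1$, since $\m\subset\g_{\geq1}$.
So Lemma \ref{lem:Average} applies to the components of $A_t\Phi_tc$ and, after the substitution $X\mapsto D_sX$, to those of $A_tK_tc$.
This proves (3).
\end{proof}

\section{Regularized integrals}\label{section:Integral}

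In this section we construct \eqref{eqn:DefI}, with estimates that are uniform in $t$.
Matrix coefficients may grow along $M$, so convergence has to come from oscillation.

\begin{lemma}\label{lem:Decay}
The following hold.
\begin{enumparen}
	\item Let $\Omega\subset\m$ be compact. For every $l$, uniformly in $X\in t\Omega$,
	\[
		|\lambda(U_t(X)v)|\lesssim\jb{X}^{-l}\|\lambda\|^*_{t,l}\|v\|_{t,l}.
	\]
	\item Let $\varphi\in C_c^\infty(\m\setminus\{0\})$. There is $l$ such that, uniformly in $s\geq1$,
	\[
		\Bigl|\int_\m\varphi(\Ad(a_s)X/t)\,\lambda(U_t(X)v)\,dX\Bigr|\lesssim(st)^{-1}\|\lambda\|^*_{t,l}\|v\|_{t,l}.
	\]
\end{enumparen}
\end{lemma}

\begin{proof}
Write $X=tx$ and $F_{\lambda,v}(x):=\lambda(U_t(tx)v)$.
By \eqref{eqn:Conj}, we have
\begin{align}
	\ii t\,\kappa(x)(Z)\,F_{\lambda,v}(x)=F_{\lambda\circ Y_t(Z),v}(x)-F_{\lambda,Y_t(Z')v}(x),\label{eqn:Parts}
\end{align}
where $Z':=e^{-\ad(x)}Z$.
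For $x\in\Omega$, Lemma \ref{lem:Free} provides a basis vector $Z$ with $t|\kappa(x)(Z)|\geq c|X|$, and $Z'$ stays bounded.
Also $|F_{\lambda,v}(x)|\lesssim\|\lambda\|^*_{t,0}\,p(v)$ on $\Omega$.
Applying \eqref{eqn:Parts} $l$ times gives (1).

For (2), we first treat $s=1$, and show that only low letters are needed.
By Lemma \ref{lem:Free} and a partition of unity, we may assume that there is a basis vector $Z\in\g_{\leq1}$ with $\kappa(x)(Z)\neq0$ on $\supp\varphi$.
Decompose $Z'=Z^-(x)+Z^+(x)$ according to $\g=\g_{\leq1}\oplus\g_{>1}$.
Since $\g_{>1}\subset\m$, \eqref{eqn:LeftInv} gives
\[
	F_{\lambda,Y_t(Z^+(x))v}(x)=t^{-1}(\xi F_{\lambda,v})(x)
\]
for a polynomial vector field $\xi$ independent of $t$.
Divide \eqref{eqn:Parts} by $\ii t\kappa(x)(Z)$, integrate against $\varphi$, and integrate the term containing $\xi$ by parts.
This expresses $\int\varphi F_{\lambda,v}\,dx$ as a finite sum of terms $t^{-j}\int\varphi'F_{\lambda',v'}\,dx$ with $j\in\{1,2\}$.
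Here $\varphi'$ is independent of $t$ and supported in $\supp\varphi$, and $(\lambda',v')$ is obtained from $(\lambda,v)$ by applying at most one low letter.
After $l$ repetitions we obtain
\begin{align}
	\Bigl|\int_\m\varphi(X/t)\lambda(U_t(X)v)\,dX\Bigr|\lesssim t^{r-l}\|\lambda\|^{*,\mathrm{low}}_{t,l}\|v\|^{\mathrm{low}}_{t,l},\label{eqn:LowEstimate}
\end{align}
where the superscript means that only words in low letters are used.

For general $s$, set $\lambda_s:=\lambda\circ\pi(a_s)^{-1}$ and $v_s:=\pi(a_s)v$.
By \eqref{eqn:Flow}, the integral in (2) equals
\begin{align}
	\det(D_s|_\m)^{-1}\int_\m\varphi\bigl(X/(st)\bigr)\,\lambda_s(U_{st}(X)v_s)\,dX.\label{eqn:Substitution}
\end{align}
By \eqref{eqn:Low}, we have $\|v_s\|^{\mathrm{low}}_{st,l}\leq\|a_s\|^b\|v\|_{t,l}$ and $\|\lambda_s\|^{*,\mathrm{low}}_{st,l}\leq\|a_s\|^b\|\lambda\|^*_{t,l}$.
The factor $\det(D_s|_\m)^{-1}\|a_s\|^{2b}$ is bounded by a power of $s$ that does not depend on $l$.
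Now apply \eqref{eqn:LowEstimate} with $st$ in place of $t$ and with $l$ large.
\end{proof}

\begin{proposition}\label{prop:Integral}
For $\lambda\in\widetilde V$ and $v\in V$, the limit
\[
	I_t(\lambda,v):=\lim_{s\to\infty}\int_\m\eta(\Ad(a_s)X/t)\,\lambda(U_t(X)v)\,dX
\]
exists and is independent of $\eta$.
In particular, $I=I_1$ and $V^0$ are defined.
Moreover, the following hold.
\begin{enumparen}
	\item $V(\m,f)\subset V^0$.
	\item $I_t(\lambda,v)=0$ for all $\lambda\in\widetilde V$ and $v\in\pi(a_t)V^0$.
	\item There is $l$ such that, uniformly in $1\leq\rho\leq t$,
	\[
		\Bigl|I_t(\lambda,v)-\int_{|X|\leq\rho}\lambda(U_t(X)v)\,dX\Bigr|\lesssim\rho^{-1}\|\lambda\|^*_{t,l}\|v\|_{t,l}.
	\]
\end{enumparen}
\end{proposition}

\begin{proof}
Except in (3), we may enlarge $p$ so that all $\|\lambda\|^*_{t,k}$ are finite.
We have $s\frac{d}{ds}\eta(\Ad(a_s)x)=\varphi(\Ad(a_s)x)$ for a fixed $\varphi\in C_c^\infty(\m\setminus\{0\})$.
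By Lemma \ref{lem:Decay} (2), the limit exists and differs from the value at $s=1$ by $\lesssim t^{-1}\|\lambda\|^*_{t,l}\|v\|_{t,l}$.
The same lemma, applied to the difference of two choices of $\eta$, shows independence.
Taking $\eta=1$ on the unit ball and using Lemma \ref{lem:Decay} (1) on $|X|>\rho$, we obtain (3).

Let $W\in\m\cap\g_j$.
The vector field $\xi_W$ preserves Haar measure, and
\[
	\xi_W(\eta\circ\Ad(a_s))=s^{-j}(\xi_W\eta)\circ\Ad(a_s).
\]
Since $\xi_W\eta$ vanishes near $0$, integration by parts in \eqref{eqn:LeftInv} and Lemma \ref{lem:Decay} (2) give $I_1(\lambda,Y_1(W)v)=0$.
This is (1).
Finally, the substitution used in \eqref{eqn:Substitution} gives $I_t(\lambda,\pi(a_t)v)=\det(D_t|_\m)\,I_1(\lambda\circ\pi(a_t),v)$, which implies (2).
\end{proof}

\section{An approximate homotopy}\label{section:Homotopy}

We now write down a contraction for the Heisenberg model, and estimate by how much it fails for finite $t$.

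\subsection{Positive degrees}

By non-degeneracy, there is a subspace $\m'\subset\g$ such that $\omega$ is a perfect pairing on $\m\times\m'$.
Normalize Lebesgue measure on $\m'$ so that Fourier inversion holds for this pairing.
Fix $\beta\in C_c^\infty(\m')$ with $\beta(0)=1$, and set
\[
	B_t(X):=\int_{\m'}\beta(Z)e^{-\ii\omega(X,Z)}U_t(Z)\,dZ\qquad(X\in\m).
\]
In this subsection, $\equiv$ between families depending on $X$ means equality modulo $t^{-1}$ times a rapidly decreasing family.
For $1\leq i\leq r$, we abbreviate $Y_t(Z_i)$ to $y_i$, and write $\nabla_i$ for $\nabla_{Z_i}$ acting in $X$.

\begin{lemma}\label{lem:B}
The families $B_t(X)$ and $\nabla_iB_t(X)$ are rapidly decreasing, and
\[
	\int_\m B_t(X)\,dX=1,\qquad B_t(X)y_i\equiv y_iB_t(X)+\nabla_iB_t(X).
\]
\end{lemma}

\begin{proof}
Rapid decrease follows by integration by parts in $Z$ and Lemma \ref{lem:Bounds} (1).
The first formula is Fourier inversion.
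By Lemma \ref{lem:Identities} (1),
\[
	[y_i,B_t(X)]=-\nabla_iB_t(X)+t^{-1}\int_{\m'}\beta(Z)e^{-\ii\omega(X,Z)}U_t(Z)L\,dZ.
\]
The last integral is rapidly decreasing by the same integration by parts.
\end{proof}

Set $T:=U_t(sX)B_t(X)$.
This family is rapidly decreasing, uniformly in $0\leq s\leq1$.
Define $H_t\colon\Cx_q\to\Cx_{q+1}$ and $E_t\colon\Cx\to\Cx$ by
\[
	H_t:=-\int_\m\int_0^1(1-s)^q\,\varepsilon(X)\otimes T\,ds\,dX,\qquad E_t:=1-[\partial_t,H_t].
\]
Both families are bounded, and $E_t$ commutes with $\partial_t$.

\begin{proposition}\label{prop:Positive}
On $\Cx_q$ with $q\geq1$, one has $E_t=O(t^{-1})$.
On $\Cx_0=V$, one has $E_t=\int_\m U_t(X)B_t(X)\,dX$.
\end{proposition}

\begin{proof}
Set $\partial':=\sum_i\iota_i\otimes y_i$.
Then $\partial_t-\partial'=O(t^{-1})$, and $\partial_t=\partial'$ on $\Cx_1$.
We have $\partial'\varepsilon(X)=Y_t(X)-\varepsilon(X)\partial'$ and $Y_t(X)T=dT/ds$.
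Hence, on $\Cx_q$,
\begin{align}
	\partial'H_t=-\iint(1-s)^q\Bigl(\frac{dT}{ds}-\varepsilon(X)\partial'T\Bigr)\,ds\,dX.\label{eqn:dH}
\end{align}
For $q=0$, the right-hand side is $1-\int U_t(X)B_t(X)\,dX$ by Lemma \ref{lem:B}.
This proves the second claim.

Let $q\geq1$.
Since $\omega(\m,\m)=0$, Lemma \ref{lem:Identities} (1) and (2) show that both $[y_i,U_t(sX)]$ and $\nabla_i(U_t(sX))-sy_iU_t(sX)$ are $t^{-1}$ times slowly increasing families, uniformly in $s$.
Together with Lemma \ref{lem:B}, this gives
\[
	Ty_i\equiv y_iT+U_t(sX)\nabla_iB_t(X)\equiv(1-s)y_iT+\nabla_iT.
\]
Insert this into $H_t\partial'$ and integrate $\nabla_iT$ by parts in $X$.
As $\sum_i\varepsilon(Z_i)\iota_i=q$ on $\Cx_q$, we obtain
\begin{align}
	H_t\partial'=-\iint\bigl((1-s)^q\varepsilon(X)\partial'T-q(1-s)^{q-1}T\bigr)\,ds\,dX+O(t^{-1}).\label{eqn:Hd}
\end{align}
Modulo $O(t^{-1})$, the sum of \eqref{eqn:dH} and \eqref{eqn:Hd} is
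\[
	-\iint\frac{d}{ds}\bigl((1-s)^qT\bigr)\,ds\,dX=\int_\m B_t(X)\,dX=1.\qedhere
\]
\end{proof}

\subsection{Degree zero}

The operator $E_t$ need not be small on all of $V$.
We show that it is small on the vectors whose regularized integrals vanish.

\begin{proposition}\label{prop:Zero}
There is $0<\delta\leq1$ such that, for each $k$, there is $k'$ with
\[
	\|E_tv\|_{t,k}\lesssim t^{-\delta}\|v\|_{t,k'}\qquad(v\in\pi(a_t)V^0).
\]
\end{proposition}

\begin{proof}
We begin by moving $U_t(X)$ across $B_t(X)$.
Let $X\in\m$ with $|X|\leq t$, let $Z\in\supp\beta$, and set $Z'':=e^{\ad(X)/t}Z$.
Then
\[
	U_t(X)U_t(Z)=e^{\ii tf(Z''-Z)}U_t(Z'')U_t(X),
\]
where $|Z''-Z|\lesssim|X|/t$ and $|tf(Z''-Z)-\omega(X,Z)|\lesssim|X|^2/t$.
By Lemma \ref{lem:Identities} (2), for $Z$ and $Z''$ in a bounded set,
\begin{align}
	p\bigl((U_t(Z'')-U_t(Z))u\bigr)\lesssim|Z''-Z|\,\|u\|_{t,1}\qquad(u\in V).\label{eqn:Lipschitz}
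\end{align}
Also $\|U_t(X)v\|_{t,1}\lesssim\jb{X}\|v\|_{t,1}$ by \eqref{eqn:Conj}.
Therefore, uniformly in $|X|\leq t$,
\begin{align}
	p\bigl(U_t(X)B_t(X)v-B_t(0)U_t(X)v\bigr)\lesssim t^{-1}\jb{X}^3\|v\|_{t,1}.\label{eqn:Swap}
\end{align}

Next we test $E_tv$ against $\lambda\in\widetilde V$.
The functional $\lambda':=\lambda\circ B_t(0)$ lies in $\widetilde V$, and $\|\lambda'\|^*_{t,l}\lesssim\|\lambda\|^*_{t,l}$ by Lemma \ref{lem:Bounds} (1).
Let $1\leq\rho\leq t$, and split the integral $\lambda(E_tv)=\int\lambda(U_t(X)B_t(X)v)\,dX$ at $|X|=\rho$.
On $|X|>\rho$ we use rapid decrease.
On $|X|\leq\rho$ we replace the integrand by $\lambda'(U_t(X)v)$ using \eqref{eqn:Swap}, and then apply Proposition \ref{prop:Integral} (2) and (3) to $\lambda'$.
For a fixed large $l$, this yields
\[
	|\lambda(E_tv)|\lesssim(\rho^{-1}+t^{-1}\rho^{r+3})\|\lambda\|^*_{t,l}\|v\|_{t,l}.
\]
With $\alpha:=1/(r+4)$ and $\rho:=t^\alpha$, we get
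\begin{align}
	|\lambda(E_tv)|\lesssim t^{-\alpha}\|\lambda\|^*_{t,l}\|v\|_{t,l}.\label{eqn:Weak}
\end{align}

To pass to a norm estimate, fix $\psi\in C_c^\infty(\mathfrak{u})$ of integral $1$, and set
\[
	\Sigma:=\int_\g\sigma^{-n}\psi(Z/\sigma)U_t(Z)\,dZ\qquad(0<\sigma\leq1).
\]
The following bounds are uniform in $\sigma$.
By \eqref{eqn:Lipschitz}, we have $p(u-\Sigma u)\lesssim\sigma\|u\|_{t,1}$.
If $\mu$ is a linear functional with $|\mu|\leq p$, then $\mu\circ\Sigma\in\widetilde V$.
Lemma \ref{lem:Identities} (3) and integration by parts give $\|\mu\circ\Sigma\|^*_{t,l}\lesssim\sigma^{-l}$.
By the Hahn--Banach theorem, \eqref{eqn:Weak} and the boundedness of $E_t$, there is $l'$ with
\[
	p(E_tv)\lesssim(\sigma+\sigma^{-l}t^{-\alpha})\|v\|_{t,l'}.
\]
Set $\delta:=\alpha/(2l+2)$ and $\sigma:=t^{-2\delta}$.
Then $p(E_tv)\lesssim t^{-2\delta}\|v\|_{t,l'}$.
Since $E_t$ is bounded, Lemma \ref{lem:Bounds} (3) gives the assertion for every $k$, with this same $\delta$.
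\end{proof}

\section{Exactness}\label{section:Exactness}

It remains to combine the homotopies for different $t$.
This completes the proof of Theorem \ref{thm:Main}, after which we return to reductive groups.

\subsection{Proof of Theorem \ref{thm:Main}}

Let $\Cx'\subset\Cx$ be given by $\Cx'_0:=V^0$ and $\Cx'_q:=\Cx_q$ for $q\geq1$.
By Proposition \ref{prop:Integral} (1), it is a subcomplex of $(\Cx,\partial)$, and it is stable under every chain map homotopic to the identity.

\begin{proposition}\label{prop:Global}
There are $k$ and maps $J_1,J_2,\ldots$ of degree one such that, for all $c\in\Cx'$,
\[
	\sup_jp(J_jc)\lesssim\|c\|_{1,k},\qquad\lim_{j\to\infty}p(c-[\partial,J_j]c)=0.
\]
\end{proposition}

\begin{proof}
Let $t$ run over the powers of $2$.
Take $e$ and $\delta$ from Propositions \ref{prop:Flow} and \ref{prop:Zero}, and fix an integer $N$ with $N\delta\geq2e+1$.
Set
\[
	R_t:=A_t^{-1}E_t^NA_t,\qquad P_t:=A_t^{-1}H_t(1+E_t+\cdots+E_t^{N-1})A_t.
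\]
Then $1-R_t=[\partial,P_t]$.
The map $A_t^{-1}E_tA_t$ preserves $\Cx'$, so Propositions \ref{prop:Positive} and \ref{prop:Zero} can be applied $N$ times in succession.
Thus, for each $k$, there is $k'$ with
\begin{align}
	|P_tc|_{t,k}\lesssim|c|_{t,k'},\qquad|R_tc|_{t,k}\lesssim t^{-2e-1}|c|_{t,k'}\qquad(c\in\Cx').\label{eqn:PR}
\end{align}

Consider the chain maps $F_t:=R_t\Phi_t=\Phi_t-[\partial,P_t\Phi_t]$.
By Proposition \ref{prop:Flow} (2), $\Phi_t$ preserves $\Cx'$, and
\[
	1-F_1=[\partial,K+P_1\Phi_1],\qquad F_t-F_{2t}=[\partial,Q_t],
\]
where $Q_t:=P_{2t}\Phi_{2t}-P_t\Phi_t-K_t$.
By Proposition \ref{prop:Flow} and \eqref{eqn:PR}, for each $k$ there is $k'$ such that, for $c\in\Cx'$,
\begin{align}
	|F_tc|_{t,k}+|F_{2t}c|_{t,k}\lesssim t^{-e-1}\|c\|_{1,k'},\qquad|Q_tc|_{t,k}\lesssim t^e\|c\|_{1,k'}.\label{eqn:FQ}
\end{align}

The homotopies $Q_t$ are too large to be summed, so we replace them by
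\[
	Q'_t:=P_t(F_t-F_{2t})+R_tQ_t.
\]
Since $R_t$ and $F_t$ are chain maps, we still have
\[
	[\partial,Q'_t]=(1-R_t)(F_t-F_{2t})+R_t(F_t-F_{2t})=F_t-F_{2t}.
\]
The chain $Q_tc$ has no component of degree zero, so it lies in $\Cx'$.
Hence \eqref{eqn:PR} and \eqref{eqn:FQ} give $|Q'_tc|_{t,0}\lesssim t^{-e-1}\|c\|_{1,k}$ for a fixed large $k$.
By Proposition \ref{prop:Flow} (1),
\begin{align}
	p(Q'_tc)+p(F_tc)\lesssim t^{-1}\|c\|_{1,k}\qquad(c\in\Cx').\label{eqn:Summable}
\end{align}
Set $J_j:=K+P_1\Phi_1+\sum_{i=0}^{j-1}Q'_{2^i}$.
Then $1-[\partial,J_j]=F_{2^j}$, and both claims follow from \eqref{eqn:Summable}, after increasing $k$ to bound $P_1\Phi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Part (1) is contained in Proposition \ref{prop:Integral}.

Let $q\geq1$ and $c\in\Cx_q$.
The chain $c_j:=c-\partial J_jc$ has the same boundary as $c$, and $c_j=J_j\partial c+(c-[\partial,J_j]c)$.
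Both $c$ and $\partial c$ lie in $\Cx'$.
So Proposition \ref{prop:Global} gives
\[
	\inf\{p(c'):c'\in\Cx_q,\ \partial c'=\partial c\}\lesssim\|\partial c\|_{1,k}.
\]
The seminorm $\|\cdot\|_{1,k}$ is continuous, and every continuous seminorm is dominated by some moderate $p$.
It follows that $\partial$ induces a topological isomorphism from the Fr\'echet space $\Cx_q/\Ker\partial$ onto $\partial\Cx_q$.
Thus $\partial\Cx_q$ is complete, and hence closed in $\Cx_{q-1}$.
In particular, $V(\m,f)=\partial\Cx_1$ is closed.

Now let $c$ be a cycle of positive degree or an element of $V^0$.
By Proposition \ref{prop:Global}, we have $p(c-\partial J_jc)\to0$.
As $p$ is arbitrary, $c$ lies in the closure of the space of boundaries, and so it is a boundary.
This proves (2) and the inclusion $V^0\subset V(\m,f)$.
The opposite inclusion is Proposition \ref{prop:Integral} (1).
\end{proof}

\subsection{Casselman--Wallach representations}

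Let $G$ be real reductive and $V$ a Casselman--Wallach representation.
Write $V=\mathcal{H}^\infty$ for a Hilbert representation $\mathcal{H}$ \cite[Chapter 11]{Wa92}.
Every continuous functional on $V$ is a finite sum of functionals $\mu\circ\pi(u)$ with $\mu\in\mathcal{H}^*$ and $u\in\mathcal{U}(\g_\CC)$.
Hence $\widetilde V$ is the G{\aa}rding space of $\mathcal{H}^*$, which equals $(\mathcal{H}^*)^\infty$ by the Dixmier--Malliavin theorem \cite{DM78}.
So $\widetilde V$ is the contragredient Casselman--Wallach representation, and its own contragredient is $V$.

\begin{corollary}
Let $\Orb$ be any nilpotent orbit.
\begin{enumparen}
	\item If $V_1,\ldots,V_m$ are the composition factors of $V$, then
	\[
		\dim\Wh_\Orb(V)=\sum_{i=1}^m\dim\Wh_\Orb(V_i)\quad\text{in }\mathbb{Z}_{\geq0}\cup\{\infty\}.
	\]
	\item The integral \eqref{eqn:DefI} induces a non-degenerate pairing $\widetilde V_{-\Orb}\times V_\Orb\to\CC$.
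\end{enumparen}
\end{corollary}

\begin{proof}
Part (1) follows from Theorem \ref{thm:IntroExact} (3).
For (2), the substitution $X\mapsto-X$ shows that $I(\lambda,v)$ is also the regularized integral for $\widetilde V$ and the datum $(S,-f,\m)$, with the roles of $\lambda$ and $v$ exchanged.
Now apply Theorem \ref{thm:Main} (3) to both $V$ and $\widetilde V$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AGS15} A.~Aizenbud, D.~Gourevitch and S.~Sahi, Twisted homology for the mirabolic nilradical, \emph{Israel J. Math.} 206 (2015), 39--88.
\bibitem{BZ76} I.~N. Bernstein and A.~V. Zelevinsky, Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field, \emph{Russian Math. Surveys} 31 (1976), no.~3, 1--68.
\bibitem{CHM00} W.~Casselman, H.~Hecht and D.~Mili\v{c}i\'c, Bruhat filtrations and Whittaker vectors for real groups, \emph{Proc. Sympos. Pure Math.} 68 (2000), 151--190.
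\bibitem{CWYZ26} K.~Y. Chan, K.~Wu, J.~Yu and H.~Zhang, Stability of the smooth Casselman--Jacquet functor, arXiv:2606.06243.
\bibitem{DM78} J.~Dixmier and P.~Malliavin, Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables, \emph{Bull. Sci. Math.} 102 (1978).
\bibitem{dC91} F.~du Cloux, Sur les repr\'esentations diff\'erentiables des groupes de Lie alg\'ebriques, \emph{Ann. Sci. \'Ecole Norm. Sup.} 24 (1991), 257--318.
\bibitem{GG02} W.~L. Gan and V.~Ginzburg, Quantization of Slodowy slices, \emph{Int. Math. Res. Not.} (2002), 243--255.
\bibitem{GGS17} R.~Gomez, D.~Gourevitch and S.~Sahi, Generalized and degenerate Whittaker models, \emph{Compos. Math.} 153 (2017), 223--256; arXiv:1502.06483.
\bibitem{GS19} D.~Gourevitch and S.~Sahi, Generalized and degenerate Whittaker quotients and Fourier coefficients, \emph{Proc. Sympos. Pure Math.} 101 (2019); arXiv:1808.00890.
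\bibitem{Ka85} N.~Kawanaka, Generalized Gelfand--Graev representations and Ennola duality, \emph{Adv. Stud. Pure Math.} 6 (1985), 175--206.
\bibitem{Ki26} M.~Kitagawa, Criteria for discrete decomposability and admissibility in the branching problem, arXiv:2609.06458.
\bibitem{Ko78} B.~Kostant, On Whittaker vectors and representation theory, \emph{Invent. Math.} 48 (1978), 101--184.
\bibitem{LM15} E.~Lapid and Z.~Mao, A conjecture on Whittaker--Fourier coefficients of cusp forms, \emph{J. Number Theory} 146 (2015), 448--505.
\bibitem{Ma90} H.~Matumoto, $C^{-\infty}$-Whittaker vectors for complex semisimple Lie groups, wave front sets, and Goldie rank polynomial representations, \emph{Ann. Sci. \'Ecole Norm. Sup.} 23 (1990), 311--367.
\bibitem{MW87} C.~M{\oe}glin and J.-L. Waldspurger, Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques, \emph{Math. Z.} 196 (1987), 427--452.
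\bibitem{NV21} P.~D. Nelson and A.~Venkatesh, The orbit method and analysis of automorphic forms, \emph{Acta Math.} 226 (2021), 1--209.
\bibitem{Ro75} F.~Rodier, Mod\`ele de Whittaker et caract\`eres de repr\'esentations, \emph{Lecture Notes in Math.} 466 (1975), 151--171.
\bibitem{SV17} Y.~Sakellaridis and A.~Venkatesh, Periods and harmonic analysis on spherical varieties, \emph{Ast\'erisque} 396 (2017).
\bibitem{Wa88} N.~R. Wallach, Lie algebra cohomology and holomorphic continuation of generalized Jacquet integrals, \emph{Adv. Stud. Pure Math.} 14 (1988), 123--151.
\bibitem{Wa92} N.~R. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem{Ya86} H.~Yamashita, On Whittaker vectors for generalized Gelfand--Graev representations of semisimple Lie groups, \emph{J. Math. Kyoto Univ.} 26 (1986), 263--298.
\end{thebibliography}

\end{document}
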